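\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,esint}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}

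\title[The SYZ conjecture in codimension two]{The SYZ conjecture in codimension two for maximal degenerations of Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every polarized maximal degeneration of $n$-dimensional Calabi--Yau manifolds, we show that the Ricci flat fiber $X_t$, scaled to have diameter about one, carries a special Lagrangian torus fibration outside $|\log|t||^{n-2+\e}$ balls of radius $|\log|t||^{-1+\e}$. This radius is essentially the size of the tori, and the exponent $n-2$ is optimal. The part of $X_t$ left out has relative volume at most $|\log|t||^{-2+\e}$. The non-Archimedean Monge--Amp\`ere equation is used only to find one almost flat region. We then spread its structure over the whole manifold, at all scales down to that of the tori.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

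\section*{Introduction}
Fix $n\ge2$, and consider the hypersurfaces
\begin{equation}\label{eq:family}
X_t=\{z_0z_1\cdots z_{n+1}+tf(z)=0\}\subset\mathbb{P}^{n+1},\tag{$\star$}
\end{equation}
where $f$ is general of degree $n+2$. More generally, let $(X_t,L)$ be any polarized algebraic family of $n$-dimensional Calabi--Yau manifolds that is \emph{maximally degenerate} at $t=0$, meaning that its essential skeleton has dimension $n$. Set
\[
T:=|\log|t||,
\]
and give $X_t$ the Ricci flat metric $g_t$ in the class $T^{-1}c_1(L)$. Its diameter stays bounded away from zero and infinity~\cite{LT}.

According to the SYZ conjecture~\cite{SYZ}, $X_t$ should be fibered by special Lagrangian tori in the class $\gamma$ of the vanishing torus. These tori have size about $1/T$. In the picture of Gross--Wilson and Kontsevich--Soibelman~\cite{GW,KS}, the fibration degenerates along a set of codimension two. Within distance roughly $1/T$ of that set the metric is highly curved, and special Lagrangians are expected to be complicated~\cite{Joyce}. Everywhere else, $X_t$ should look like a flat torus times Euclidean space.

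What has been proved in general is the \emph{weak} SYZ conjecture: a fibration exists on a subset whose relative volume tends to one. Li obtained this for the Fermat family, along subsequences~\cite{LiFermat}, and reduced the general case to a property of the non-Archimedean Monge--Amp\`ere equation~\cite{LiNA}. Hultgren, Jonsson, Mazzon and McCleerey then treated~\eqref{eq:family} in~\cite{HJMM}. The general case follows from recent work of Blum--Liu and Li~\cite{BL,Li26}. These arguments produce a fibration over compact subsets of an open set of full measure in the skeleton. They give no rate, and they do not reach the scale of the tori.

Our first result constructs the fibration on all of the region where the picture above predicts it, up to an arbitrarily small loss in the exponents.
\begin{thmA}
Let $(X_t,L)$ be a polarized maximal degeneration, and let $\e>0$. For all sufficiently small $t$, there is an open set $U_t\subset X_t$, smoothly fibered by special Lagrangian tori in the class $\gamma$, such that $X_t\setminus U_t$ is covered by at most $T^{n-2+\e}$ balls of radius $T^{-1+\e}$. Moreover,
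\[
\vol(X_t\setminus U_t)\le T^{-2+\e}\vol(X_t).
\]
\end{thmA}
The covering bound is the one satisfied by a set of codimension two, viewed at the scale of the fibers. In no dimension can $n-2$ be replaced by a smaller number, see~\S\ref{sec:sharp}. The theorem says nothing about the inside of the exceptional balls. In particular, it does not decide the strong form of the conjecture~\cite{LiSurvey}, which asks for a global fibration with singular fibers.

We deduce Theorem~A from a statement about a single manifold. Here it is convenient to rescale, so that the tori have size about one and the manifold has size about $T$. Let $\BB_r\subset\R^n$ be the ball of radius $r$. For a flat torus $F=\R^n/\Gamma$, the \emph{standard structure} on $F\times\R^n$ is $\sum d\theta_a\wedge d\xi_a$ together with $\bigwedge(d\theta_a+id\xi_a)$.

\begin{thmB}
For every $n\ge2$ there is $\delta_*>0$, and for all $\Lambda\ge1$ and $\e>0$ there are $T_0$ and $C$, with the following property. Let $(X,\om,\Om)$ be a compact Calabi--Yau manifold of dimension $n$, with its Ricci flat metric. Let $T\ge T_0$, and assume:
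\begin{itemize}
\item[(H1)] $\diam X\le\Lambda T$;
\item[(H2)] the periods of $\om$ lie in $a\Z$ for some $a\ge T/\Lambda$;
\item[(H3)] there is an embedding $F\times\BB_{T/\Lambda}\subset X$, with $F$ a flat torus of volume one and diameter at most $\Lambda$, on which $(\om,\Om)$ is within $\delta_*$ of the standard structure in $C^0$; and $\gamma:=[F]$ satisfies $\int_\gamma\Om=1$.
\end{itemize}
Then there is an open set $U\subset X$, smoothly fibered by special Lagrangian tori in the class $\gamma$, such that for all $x\in X$ and $T^\e\le r\le T$:
\begin{itemize}
\item[(i)] $C^{-1}r^n\le\vol B_r(x)\le Cr^n$;
\item[(ii)] $B_r(x)\setminus U$ is covered by at most $T^\e r^{n-2}$ balls of radius $T^\e$, and has volume at most $T^\e r^{n-2}$;
\item[(iii)] the fibers have diameter at most $T^\e$, and on $U$ the curvature is at most $1$ and the injectivity radius is at least $T^{-\e}$.
\end{itemize}
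\end{thmB}
Thus one almost flat region forces the SYZ structure in every ball, including those centered at the most singular points of $X$. For degenerations, this has the following consequence.
\begin{corC}
Let $\e>0$ and let $t$ be small. Every point of $X_t$ is within distance $T^{-1+\e}$ of a special Lagrangian torus in the class $\gamma$. Every ball of radius $r\in[T^{-1+\e},1]$ has relative volume comparable to $r^n$.
\end{corC}

\subsection*{Strategy}
We argue by descending induction on the scale. Call a ball \emph{standard} if it is close to a ball in $\R^n$, through a harmonic map whose fibers are almost Lagrangian, have class $\gamma$, and are not too long and thin. Most points of a standard ball lie on almost flat special Lagrangian tori. Since these tori are exactly Lagrangian, the condition improves itself, and it passes to any neighboring ball that is close to $\R^n$. By a theorem of Colding and Naber~\cite{CN}, it then spreads over almost all of any limit space.

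The tori are minimal, so the Bochner inequality holds in the limit with dimension $n$ instead of $2n$. This is a weak form of Calabi's observation that real Monge--Amp\`ere metrics have nonnegative Ricci curvature~\cite{Cal}. Quantitative stratification, in the sense of Cheeger and Naber~\cite{ChN,ABS}, now bounds the number of balls that are not almost flat.

There are about $\log T$ scales to cross, and compactness arguments alone would let two things go wrong: the volume ratios could drift to zero, and the tori could degenerate. We control both with the entropy of the heat kernel. Its monotonicity holds in dimension $n$, with summable errors. The defect in the monotonicity formula bounds the change in the shape of the tori, through a comparison of small balls along almost Killing fields. The latter idea is borrowed from Kapovitch--Wilking~\cite{KW} and~\cite{CN}.

\subsection*{Structure}
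After preliminaries in~\S\ref{sec:prel}, we construct special Lagrangian tori in standard balls in~\S\ref{sec:tori}, and study limit spaces in~\S\ref{sec:limits}. The counting estimate is proved in~\S\ref{sec:count}, and the entropy estimates in~\S\ref{sec:entropy}. The main results are deduced in~\S\ref{sec:proofs}.

\subsection*{Notation}
We normalize $\Om$ so that it has the same pointwise norm as the standard form. We write $\fint$ for an average, and \emph{fraction} for relative volume. A quantity tending to $0$ with $\delta$ is denoted by $\Psi(\delta)$. Through~\S\ref{sec:limits}, the constants $C,c$ depend only on $n$, unless stated otherwise. We freely use the Bishop--Gromov, Poincar\'e and segment inequalities, and the Cheng--Yau gradient estimate. Their constants depend only on $n$.

\section{Preliminaries}\label{sec:prel}
In this section, $X$ is a compact Ricci flat K\"ahler manifold of complex dimension $n$, with complex structure $J$.

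\subsection{Charts}
A \emph{$\delta$-splitting map} on $B_r(x)$ is a harmonic map $u\colon B_{100r}(x)\to\R^k$ with $u(x)=0$, $|\nabla u|\le C$ and
\[
\fint|\langle\nabla u_a,\nabla u_b\rangle-\delta_{ab}|\le\delta,\qquad r^2\fint|\nabla^2u|^2\le\delta^2.
\]
The second quantity is the \emph{energy} of $u$. We call $u$ a \emph{$\delta$-chart} if $k=n$ and $u$ is a $\delta r$-Gromov--Hausdorff approximation to $\BB_{100r}$. A chart is proper over $\BB_{90r}$, so its regular fibers define a class $[u]\in H_n(X,\Z)$. With suitable orientations,
\begin{equation}\label{eq:coarea}
\int_{u^{-1}(A)}du_1\wedge\dots\wedge du_n\wedge\Om=|A|\int_{[u]}\Om\qquad\text{for }A\subset\BB_{90r}.
\end{equation}

The \emph{defect} of a ball is
\[
e(x,r):=\min\Big\{1,\ \inf_u\ r^2\fint_{B_{200r}(x)}|\nabla^2u|^2\Big\},
\]
where $u\colon B_{200r}(x)\to\R^n$ is harmonic, with $\fint\langle\nabla u_a,\nabla u_b\rangle=\delta_{ab}$. When the defect is small, a nearly minimizing $u$ restricts to a splitting map on $B_r(x)$.
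\begin{lem}\label{lem:defect}
If $y\in B_{2r}(x)$, then $e(y,r/4)\le Ce(x,r)$. For every $A\ge2$ there is $\eta>0$ such that $e(x,r)\le\eta$ implies
\[
\fint_{B_r(x)}e(y,r/A)\,dy\le CA^{-2}e(x,r),
\]
with $C$ independent of $A$.
\end{lem}
\begin{proof}
Let $u$ be a competitor for $e(x,r)$, with energy small in terms of $A$. By the Poincar\'e inequality, the mean of $\langle\nabla u_a,\nabla u_b\rangle$ over $B':=B_{200r/A}(y)$ is close to $\delta_{ab}$. After a linear change of $u$, we get $e(y,r/A)\le2(r/A)^2\fint_{B'}|\nabla^2u|^2$. Both claims follow, the second by Fubini's theorem.
\end{proof}

\subsection{Limit spaces}
We use the following facts about pointed measured limits $(Z,m)$ of rescaled manifolds of nonnegative Ricci curvature.
\begin{itemize}
\item[(L1)] If $Z=\R^k$, the approximating unit balls eventually carry $\delta$-splitting maps to $\R^k$, for every $\delta$. For $k=n$ these are $\delta$-charts, and the defects tend to $0$. Conversely, a $\delta$-splitting map to $\R^k$ is the first component of a $\Psi(\delta)$-approximation to a ball in a product $\R^k\times Z'$. See~\cite{CC}.
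\item[(L2)] There is an integer $k=\dim Z$ such that almost every point is \emph{regular}, that is, has $\R^k$ as its only tangent cone. Almost every pair of points lies in the interior of a limit geodesic, and the segment between them consists of regular points. Along this segment, the rescaled balls $s^{-1}B_s$ vary H\"older continuously, uniformly in small $s$. See~\cite{CN}. The dimension is lower semicontinuous~\cite{Kit}. Hence, if $\dim Z=n$, then $\delta$-splitting maps to $\R^n$ on balls converging to a ball in $Z$ are eventually $\Psi(\delta)$-charts.
\item[(L3)] The heat semigroups $h_\tau$ converge~\cite{GMS,AH}. If
\begin{equation}\label{eq:BL}
|\nabla h_\tau\phi|^2+\tfrac{2\tau}{n}(\Delta h_\tau\phi)^2\le h_\tau|\nabla\phi|^2
\end{equation}
on $Z$, then $Z$ is an $\RCD(0,n)$ space~\cite{EKS}. If moreover $\dim Z=n$, then $m$ is a constant multiple of the Hausdorff measure $\cH^n$~\cite{BGHZ}. Such \emph{noncollapsed} spaces satisfy $\cH^n(B_r)\le|\BB_r|$, the Bishop--Gromov inequality in dimension $n$, and volume convergence. Balls of almost maximal volume are almost Euclidean~\cite{DG}.
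\item[(L4)] Let $Z$ be noncollapsed, with $\cH^n(B_1(z))\ge\theta$, and let $\eta>0$. Let $S_s\subset B_3(z)$ be the set of points at which no ball of radius $s'\in[s,1]$ is $\eta s'$-close to a ball about the vertex of a cone $\R^{n-1}\times C(Y)$. Then the $s$-neighborhood of $S_s$ has measure at most $C(n,\theta,\eta)s^{2-\eta}$~\cite{ABS}. By compactness, a ball that is $\eta$-close to such a cone is $\Psi(\eta)$-close to a ball in $\R^n$, or to a ball in a half-space centered on the boundary.
\end{itemize}

\subsection{The heat kernel}\label{sec:heat}
Fix $x\in X$. Let $H=e^{-f}$ be the heat kernel based at $x$ at time $\tau$, and set
\[
S:=\int fH,\qquad I:=\int|\nabla f|^2H=\int\Delta f\,H,\qquad M:=\int|\nabla^2f|^2H.
\]
Then $S'=I$ and $I'=-2M$, see~\cite{Ni}. The two-sided Gaussian bounds and gradient estimates of~\cite{LY,Ham} give
\begin{equation}\label{eq:heat}
S=\log\vol B_{\sqrt\tau}(x)+O(1),\qquad I\le\frac n\tau,\qquad|\nabla f|\le\frac C{\sqrt\tau}\Big(1+\frac{d(x,\cdot)}{\sqrt\tau}\Big).
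\end{equation}

\subsection{The local volume}
Set $v(y):=\int_X(2-d(y,z))_+\,dz$, which is comparable to $\vol B_1(y)$. Let $N:=C-\log v$, with $C$ chosen so that $N\ge0$. Then $|\nabla N|\le C$. The function $N$ will measure how long and thin the tori are. We write $N_B$ for a median of $N$ on a ball $B$, and $W\cdot N$ for its derivative along a vector field $W$.
\begin{lem}\label{lem:Killing}
We have $|W\cdot N|(y)\le C\sup_{B_2(y)}|\nabla W|$ almost everywhere, and
\[
\int_{B_1(x)}|W\cdot N|\le C\int_{B_3(x)}|\nabla W|.
\]
\end{lem}
\begin{proof}
Differentiate under the integral, and integrate by parts in $z$:
\[
W\cdot v(y)=-\int_{B_2(y)}\big(\langle W(y),\nabla_yd\rangle+\langle W(z),\nabla_zd\rangle\big)\,dz+\int(2-d)_+\dv W.
\]
The first integrand equals $\int_\sigma\langle\nabla_{\sigma'}W,\sigma'\rangle$, where $\sigma$ is the minimizing geodesic from $y$ to $z$. This gives the first bound. The second follows by integrating in $y$ and applying the segment inequality.
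\end{proof}

\section{Special Lagrangian tori in standard balls}\label{sec:tori}
From now on, $X$ satisfies (H1)--(H3), $\e$ is small in terms of $n$, and $T$ is large. We set
\[
E:=T^\e,\qquad D:=E^{2n+1},\qquad R:=E^{2n+3}.
\]
Exponents $K_1\ll K_2\ll K$, depending only on $n$, will be fixed along the way. By (H1), (H3) and Bishop--Gromov, $N\le C\log T$ on $X$.

\subsection{Flat boxes}
\begin{defi}
A \emph{flat box} is an embedding $F\times\BB_R\subset X$, where $F$ is a flat torus of volume at most $3$, diameter at most $D$ and systole at least $E^{-3}$, such that on $F\times\BB_R$ the form $\om$ is exact and $(\om,e^{i\vartheta}\Om)$ is within $E^{-K_1}$ of the standard structure in $C^3$, for some $\vartheta$.
\end{defi}
The next lemma is the usual perturbation argument of~\cite{McL,Zha}, with attention to the constants.
\begin{lem}\label{lem:box}
In a flat box, a neighborhood of $F\times\BB_{R/2}$ is smoothly fibered by special Lagrangian tori, whose phase is that of $\int_F\Om$. The fibration is within $E^{-K_1/2}$ of the projection in $C^1$. If a fiber of another flat box meets $F\times\BB_{R/3}$, then it is one of these tori.
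\end{lem}
\begin{proof}
Rotate $\Om$ so that $\int_F\Om>0$. Then $\om$ and $\im\Om$ restrict to exact forms on every graph over $F$. On $1$-forms orthogonal to the parallel ones, $d+d^*$ has an inverse of norm at most $E^C$ in H\"older spaces. So for each $\xi\in\BB_{3R/4}$, the contraction mapping principle gives such a form $\alpha_\xi$, of $C^{2,1/2}$-norm at most $E^{C-K_1}$, for which the graph of $\xi+\alpha_\xi$ is special Lagrangian. It is unique among forms of norm at most $E^{-C}$, and its derivative in $\xi$ is at most $E^{C-K_1}$. For $K_1$ large, these graphs form the required fibration.

Let $L'$ be a fiber of another box. It has diameter at most $2D$, and second fundamental form at most $E^{C-K_1}$. If it meets $F\times\BB_{R/3}$, it lies in $F\times\BB_{R/2}$. The coordinates $\xi_a$ have very small Hessians on the closed manifold $L'$, hence very small gradients. Thus $L'\to F$ is a covering, and $L'$ lifts to an almost constant graph in the corresponding cover of the box. That cover obeys similar bounds, so by uniqueness $L'$ is a fiber.
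\end{proof}

Let $\cG\subset X$ be the union, over all flat boxes, of the fibers meeting $F\times\BB_{R/4}$. It is an open set, smoothly fibered by minimal Lagrangian tori. On $\cG$, let $P$ be the orthogonal projection onto the normal space of the fiber, and set $P:=0$ outside $\cG$.
\begin{lem}\label{lem:vertical}
\begin{itemize}
\item[(i)] If $y\in\cG$, and $w$ is harmonic on $B_{2R}(y)$ with $|\nabla w|\le C$, then $|\nabla w-P\nabla w|(y)\le CE^{-1}$.
\item[(ii)] If $\cG'\subset\cG$ is a measurable union of fibers $L$, then for any smooth $f$ and continuous $\xi$,
\[
\Big|\int_{\cG'}\xi\,\big(\Delta f-\tr(P\nabla^2f)\big)\Big|\le C\int_{\cG'}\big(\osc_L\xi+E^{-1}|\xi|\big)|\nabla^2f|.
\]
\end{itemize}
\end{lem}
\begin{proof}
Interior estimates on the universal cover of the box give $|\nabla^2w|\le C/R$ along the fiber $L$ through $y$. Since $w|_L$ has a critical point, its gradient is at most $CD/R$. This proves~(i).

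As $L$ is minimal, the restriction of $\Delta f-\tr(P\nabla^2f)$ to $L$ equals $\Delta_Lf$, which has integral zero. Now disintegrate the volume along the fibers. By Lemma~\ref{lem:box}, the conditional measures have density $1+O(E^{-1})$ with respect to the normalized Riemannian measures. This proves~(ii).
\end{proof}

\subsection{Regularity from an almost parallel frame}
Given a map $u$ to $\R^n$, we call the $2n$ vector fields $\nabla u_a,J\nabla u_a$ the \emph{frame} of $u$, and denote them by $V_i$.
\begin{prop}\label{prop:reg}
Let $u\colon B_{4R}(y)\to\R^n$ be harmonic, with $|\nabla u|\le C$. Assume that:
\begin{itemize}
\item[(a)] $\fint|\nabla^2u|^2\le E^{-K_2}$;
\item[(b)] the mean Gram matrix of the frame has eigenvalues in $[\frac12,2]$;
\item[(c)] $N(y)\le2\log E$.
\end{itemize}
Then $u$ is a submersion on $B_{2R}(y)$, and $|\nabla^2u|\le E^{-K_1}$ there. If the component $F$ of the fiber of $u$ through $y$ has volume at most $2$, then $F$ is the central torus of a flat box. In particular, $y\in\cG$.
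\end{prop}
\begin{proof}
Call a quantity \emph{tiny} if it is at most $E^{C-K_2/2}$. We take $K_2$ large at the end.

\smallskip
\emph{Step 1: the harmonic radius.} Fix $z\in B_{3R}(y)$. By~(c) and Bishop--Gromov, $\vol B_1(z)\ge E^{-C}$. For the heat kernel based at $z$, the function $\mathcal{W}:=\tau I+S-n\log\tau$ satisfies
\[
\mathcal{W}'=-2\tau\int\Big|\nabla^2f-\frac g{2\tau}\Big|^2H.
\]
By~\eqref{eq:heat}, it is bounded above, and $\mathcal{W}(1)\ge-C\log E$. So, given $\eta>0$, there is $\tau\in[E^{-C/\eta},1]$ for which $b:=2\tau f$ satisfies $\fint_B|\nabla^2b-g|^2\le C\eta$ and $|\nabla b|\le C\sqrt\tau$ on $B:=B_{200\sqrt\tau}(z)$. We will fix $\eta$ in terms of $n$.

By~(a), $\fint_B|\nabla V_i|^2$ is tiny. By the Poincar\'e inequality, (b) holds on $B$ up to a tiny error. After a constant linear change, we may assume that the $V_i$ are orthonormal in the mean on $B$. The functions $h_i:=\langle\nabla b,V_i\rangle$ then satisfy $\fint_B|\nabla h_i-V_i|^2\le C\eta$. Since $\dv V_i$ is tiny in the mean, the same bound holds for the harmonic functions with the same boundary values. These form a $\Psi(\eta)$-splitting map to $\R^{2n}$. For $\eta$ small, (L1) and the theorems of Colding and Anderson~\cite{Col,And} show that the harmonic radius at $z$ is at least $c\sqrt\tau\ge E^{-C}$.

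\smallskip
\emph{Step 2: flatness.} Elliptic estimates now show that $\nabla^2u$ and its first few derivatives are tiny on $B_{5R/2}(y)$. So the $V_i$ form an almost parallel frame. The curvature is tiny as well, since $\Rm(\cdot,\cdot)V_i$ is the antisymmetrization of $\nabla^2V_i$. By Lemma~\ref{lem:Killing}, $N$ varies by less than $1$ on $B_{2R}(y)$. Hence the injectivity radius there is at least $cE^{-2}$, by~\cite{CGT}.

\smallskip
\emph{Step 3: the fiber.} The second fundamental form of $F$ is tiny, so its intrinsic balls of radius $cE^{-2}$ have volume at least $cE^{-2n}$. As $\vol F\le2$, it follows that $F$ is closed, of diameter at most $CE^{2n}$. It inherits an almost parallel orthonormal frame.

Let $\psi\colon\BB_{10D}\to F$ be given by the flows of the constant combinations of this frame, starting at $y$. These flows commute up to tiny errors. So $\psi^{-1}(y)$ is $cE^{-2}$-separated, $CE^{2n}$-dense, and closed under sums and differences in $\BB_{9D}$ up to tiny errors. Choosing a reduced basis, we find a lattice $\Gamma$ that agrees with it in $\BB_{5D}$ up to a tiny error. Patching the translates of $\psi$ by a partition of unity gives a diffeomorphism $\R^n/\Gamma\to F$, which is an isometry up to a tiny error, with derivatives.

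The group $H_2(F,\Z)$ is generated by tori of area at most $CD^2<T/\Lambda$. By~(H2), $\om|_F$ is exact. It is also almost parallel, hence tiny. Thus $J$ maps $TF$ to the normal bundle up to a tiny error, and $\Om|_F$ has almost constant phase. The flows of an orthonormalization of the $\nabla u_a$, starting from $F$, now give a flat box.
\end{proof}

\subsection{Standard balls}
We fix small constants $\delta_0\ll\beta$, depending only on $n$. For a chart $u$, let $G_{ab}:=\langle\nabla u_a,\nabla u_b\rangle$ and $\Pi_{ab}:=\om(\nabla u_a,\nabla u_b)$.
\begin{defi}
Let $\delta\le\delta_0$. A ball $B=B_r(x)$ with $r\ge E^K$ is \emph{$\delta$-standard} if $N_B\le\frac32\log E$, and $B$ carries a $\delta$-chart $u$ with $[u]=\pm\gamma$ and $\fint|\Pi|\le\beta$.
\end{defi}
\begin{prop}\label{prop:standard}
Let $B=B_r(x)$ be $\delta_0$-standard. Normalize its chart $u$ so that $G$ has mean the identity. Let $e$ be the energy of $u$, and $\eta:=\sqrt e+E^{-1}$. Then:
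\begin{itemize}
\item[(i)] $|N-N_B|\le1$ on $B_{50r}(x)$, outside a fraction $C\sqrt e$;
\item[(ii)] the means of $1_{X\setminus\cG}$, $|\Pi|$ and $|\sum du_a\otimes du_a-P|$ over $B_{50r}(x)$ are at most $C\eta$;
\item[(iii)] $\vol u^{-1}(\BB_r)=(1+O(\eta))|\BB_r|$.
\end{itemize}
\end{prop}
\begin{proof}
Define $\Theta$ by $du_1\wedge\dots\wedge du_n\wedge\Om=\Theta\,d\!\vol$, with the sign chosen so that $[u]=\gamma$. Then $|\Theta|^2=\det(G+i\Pi)$. The gradients of $G$, $\Pi$ and $\Theta$ are bounded by $C|\nabla^2u|$. So each of these differs from its mean by at most $C\sqrt e$ on average. Let $b\le\beta$ be the norm of the mean of $\Pi$.

Let $\chi\in[0,1]$ be a Lipschitz function of the Gram matrix of the frame, equal to $1$ within distance $\frac14$ of the identity, and to $0$ beyond distance $\frac12$. Then $\chi=1$ outside a fraction $C\sqrt e$. Where $\chi>0$, we have $|\nabla N|\le C\sum|V_i\cdot N|$. By Lemma~\ref{lem:Killing}, the gradients of the two functions $\chi\min\{1,(N-N_B)_\pm\}$ have mean at most $C\sqrt e/r$ over $B_{60r}(x)$. Each function vanishes on half of $B$, so the Poincar\'e inequality gives~(i).

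By~\eqref{eq:coarea}, the mean of $\Theta$ over $u^{-1}(\BB_{60r})$ is real and positive. Hence $|\Theta-1|$ and $|\Jac u-1|$ have mean at most $C(\sqrt e+b)$. Every regular fiber has volume at least $\int_\gamma\re\Om=1$, and by the coarea formula,
\[
\int_{\BB_{60r}}\big(\vol u^{-1}(\xi)-1\big)\,d\xi=\int_{u^{-1}(\BB_{60r})}(\Jac u-\re\Theta).
\]
So the fibers of volume greater than $2$ fill a fraction at most $C(\sqrt e+b)$.

By Chebyshev's inequality, hypothesis~(a) of Proposition~\ref{prop:reg} holds outside a fraction $CE^{K_2}r^{-2}\le E^{-1}$, if $K$ is large. Hypothesis~(b) holds outside a fraction $C\sqrt e$, and so does~(c), by~(i). Therefore $X\setminus\cG$ fills a fraction at most $C(\eta+b)$, which is less than $\frac12$.

At points of $\cG$, Lemma~\ref{lem:vertical}(i) shows that the $\nabla u_a$ are within $CE^{-1}$ of the normal space of the fiber, which is Lagrangian. Thus $|\Pi|\le CE^{-1}$ on half of the ball, and so $b\le C\eta$. This gives~(ii), and then~\eqref{eq:coarea} gives~(iii).
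\end{proof}

\begin{cor}\label{cor:prop}
Let $B=B_r(x)$ be $\delta_0$-standard. Let $u'$ be a $\delta_0$-chart on $B'=B_{r'}(x')$, where $r/4\le r'\le4r$ and $d(x,x')\le r$. Then $[u']=\pm\gamma$, $\fint|\Pi(u')|\le\beta$, and $|N_{B'}-N_B|\le1$.
\end{cor}
\begin{proof}
After a Euclidean motion, $|u'-u|\le\Psi(\delta_0)r$ on $B_{20r}(x)$. The linear homotopy shows that the fiber classes agree. By the gradient estimate, $|\nabla u'-\nabla u|\le\Psi(\delta_0)$ on $B_{10r}(x)$. Now apply Proposition~\ref{prop:standard}(i)--(ii), and the Poincar\'e inequality for $\Pi(u')$.
\end{proof}

\section{Limits of standard balls}\label{sec:limits}
Fix $\delta_1\ll\delta_0$, depending only on $n$. Consider manifolds $X_j$ as above, with $T_j\to\infty$. A sequence of balls $B_{r_j}(x_j)\subset X_j$, with $E_j^{K+1}\le r_j\le T_j$, is \emph{admissible} if they contain $\delta_1$-standard balls $B_j$, of radius comparable to $r_j$, with $N_{B_j}\le\log E_j$.

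Divide distances by $r_j$ and volumes by $r_j^n$. By Proposition~\ref{prop:standard}(iii), a subsequence converges to a pointed space $(Z,m)$, with $m$ locally finite and nonzero. Below, $y_j$ and $y_j'$ denote convergent sequences of points, and radii are measured after rescaling.

\begin{prop}\label{prop:limit}
There is $\eta_0=\eta_0(n)>0$ such that every admissible sequence has the following properties.
\begin{itemize}
\item[(i)] On bounded sets, $1_\cG\to1$ in measure, and $N-N_{B_j}$ is bounded above in measure.
\item[(ii)] $Z$ is a noncollapsed $\RCD(0,n)$ space, and $m=\cH^n$.
\item[(iii)] For every $\eta>0$ there is $\eta'=\eta'(n,\eta)>0$ such that $e(y_j,s)\le\eta'$ implies $\limsup e(y_j',s')\le\eta$, whenever $d(y_j,y_j')\le2s$ and $0<s'\le s/4$.
\item[(iv)] If $e(y_j,s)\le\eta_0$, then for large $j$ the ball $B=B_s(y_j)$ is $\delta_1$-standard, with any nearly minimizing map as its chart, and $N_B\le N_{B_j}+O(1)$.
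\item[(v)] There is $\eta=\eta(n)>0$ such that no ball $B_s\subset Z$ is $\eta s$-close to a ball in a half-space centered on the boundary.
\end{itemize}
\end{prop}
\begin{proof}
\emph{Step 1: the dimension.} Let $k=\dim Z$. The charts on $B_j$ converge to a harmonic map whose differential has rank $n$ on a set of positive measure, so $k\ge n$. By Proposition~\ref{prop:standard}, any weak limit of the functions $1_\cG$ exceeds $\frac12$ on a set of positive measure. Choose a regular Lebesgue point of this limit in that set. Small balls around it carry arbitrarily good splitting maps to $\R^k$, and $\cG$ fills half of each. At points of $\cG$, the gradients of these maps lie almost in an $n$-dimensional space, by Lemma~\ref{lem:vertical}(i). Hence $k=n$.

\smallskip
\emph{Step 2: almost every point.} Call a ball in $Z$ \emph{good} if it is a limit of $\delta_0$-standard balls $B$ with $N_B\le N_{B_j}+O(1)$. Corollary~\ref{cor:prop} can be iterated any fixed number of times, since $\log E_j\to\infty$ and $r_j/E_j^K\to\infty$.

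By the weak type maximal inequality, there is a set of positive measure of points $z$ in the limit of $B_j$ such that the chart of $B_j$ is eventually $\Psi(\delta_1)$-splitting on the balls converging to $B_s(z)$, for each small enough fixed $s$. This includes all $s$ up to a quarter of the radius of the limit ball. By~(L2), these restrictions are $\delta_0$-charts. By Corollary~\ref{cor:prop}, all these balls $B_s(z)$ are good.

By~(L2), almost every $z'\in Z$ is joined to such a point $z$ by a segment along which all sufficiently small balls are uniformly close to Euclidean. Using~(L1), and Corollary~\ref{cor:prop} along a chain of balls, we find that all small balls around $z'$ are good. Their energies can be taken to tend to $0$ with the radius. Proposition~\ref{prop:standard} and the Vitali covering theorem now give~(i). They also give
\begin{equation}\label{eq:density}
\lim_{s\to0}m(B_s(z'))/|\BB_s|=1\qquad\text{for almost every }z'.
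\end{equation}

\smallskip
\emph{Step 3: the Bochner inequality.} Let $\phi$ and $\xi\ge0$ be compactly supported Lipschitz functions on $Z$. Approximate them, strongly in $W^{1,2}$, by uniformly Lipschitz functions $\phi_j$ and $\xi_j\ge0$ on $X_j$. The Bochner formula gives
\[
\int\xi_j\big(h_\tau|\nabla\phi_j|^2-|\nabla h_\tau\phi_j|^2\big)=2\int_0^\tau\!\!\int(h_s\xi_j)\,|\nabla^2h_{\tau-s}\phi_j|^2\,ds.
\]
Fix $s$, and set $f_j:=h_{\tau-s}\phi_j$. The Hessians of the $f_j$ are bounded in $L^2$, and $\Delta f_j\to\Delta h_{\tau-s}\phi$. The diameters of the fibers tend to $0$. So~(i) and Lemma~\ref{lem:vertical}(ii) show that $\tr(P\nabla^2f_j)$ converges weakly to $\Delta h_{\tau-s}\phi$.

Since $|\nabla^2f_j|^2\ge\frac1n\tr(P\nabla^2f_j)^2$, lower semicontinuity and Jensen's inequality yield
\[
h_\tau|\nabla\phi|^2-|\nabla h_\tau\phi|^2\ge\frac2n\int_0^\tau h_s\big((\Delta h_{\tau-s}\phi)^2\big)\,ds\ge\frac{2\tau}n(\Delta h_\tau\phi)^2.
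\]
This is~\eqref{eq:BL}. Now (L3) and~\eqref{eq:density} give~(ii).

\smallskip
\emph{Step 4: balls of small defect.} If $e(y_j,s)$ is small, the limit ball is almost Euclidean, by~(L2). By~(L3), so are all smaller balls near its center. This gives~(iii): use~(L1) when $s'/s$ is small, and restrict a nearly minimizing map otherwise.

For $\eta_0$ small, the balls in~(iii) therefore carry $\delta_1$-charts, and so does $B_s(y_j)$. Start from a small good ball near the limit of $y_j$, and enlarge it step by step using Corollary~\ref{cor:prop}. This proves~(iv).

\smallskip
\emph{Step 5: no boundary.} Suppose that a ball in $Z$ is very close to a half-ball. Using a partition of unity, we get continuous Gromov--Hausdorff approximations $u_j$ from balls in $X_j$ to the half-ball. Viewed as maps to $\R^n$, they are proper over a smaller round ball, so they have a fiber class. This class is zero, since half of that ball is missed. On the other hand, over an interior ball $u_j$ is uniformly close to a chart, whose class is $\pm\gamma$ by~(iv). As $\gamma\ne0$, this proves~(v).
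\end{proof}

\section{Counting the singular balls}\label{sec:count}
Let $c_0>0$ be a small constant, to be chosen in~\S\ref{sec:proofs}. From now on, constants may also depend on $c_0$, $\Lambda$ and $\e$.
\begin{defi}
A ball $B_r(x)$ with $E^{K+1}\le r\le T$ is \emph{tame} if it contains a $\delta_1$-standard ball $B$ of radius $c_0r$ with $N_B\le\log E$.
\end{defi}
Any sequence of tame balls with $T_j\to\infty$ is admissible. Arguing by contradiction, we obtain from Proposition~\ref{prop:limit} that, for $T$ large, every tame ball satisfies
\begin{equation}\label{eq:tame}
C^{-1}r^n\le\vol B_r(x)\le Cr^n,
\end{equation}
and is $\delta_1$-standard whenever $e(x,r)\le\eta_0$. In that case, any nearly minimizing map serves as its chart.

\begin{prop}\label{prop:decay}
For every $A'$ there is $A\ge A'$ such that, for $T$ large, every tame ball satisfies
\[
\fint_{B_r(x)}e(y,r/A)\,dy\le A^{-2+\e/2}e(x,r).
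\]
\end{prop}
\begin{proof}
We take $A=4A_1^k$, choosing first $A_1$ and then $k$. Let $\eta_1$ be the threshold in Lemma~\ref{lem:defect} for $A_1$. Set $r_i:=A_1^{-i}r/4$ and $B_i:=B_{r+2r_i}(x)$, and define
\[
m_i:=\frac1{\vol B_r(x)}\int_{B_i}e(y,r_i)\,dy,\qquad p_i:=\frac{\vol\{y\in B_i\mid e(y,r_i)>\eta_1\}}{\vol B_r(x)}.
\]
Lemma~\ref{lem:defect} and Fubini's theorem give
\[
m_0\le Ce(x,r),\qquad m_{i+1}\le CA_1^{-2}m_i+Cp_i,
\]
with $C=C(n)$. Choose $A_1$ so that $C\le A_1^{\e/4}$.

By Proposition~\ref{prop:limit}(iii), there is $\eta'>0$, independent of $k$, such that $e(x,r)\le\eta'$ implies $p_0=\dots=p_k=0$ when $T$ is large in terms of $k$. In this case, $m_k\le CA_1^{-k(2-\e/4)}e(x,r)$, which suffices for $k$ large.

Now assume $e(x,r)>\eta'$. We apply~(L4) to limits of tame balls, with $\eta\le\e/4$ small in terms of $\eta_1$. Half-spaces are excluded by Proposition~\ref{prop:limit}(v). So a point outside $S_s$ is the center of an almost Euclidean ball of radius at least $s$. By~(L1) and Proposition~\ref{prop:limit}(iii), the approximating points have defect less than $\eta_1$ at each scale below a fixed multiple of $s$. It follows that
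\[
p_i\le C'A_1^{-i(2-\e/4)}\qquad(0\le i\le k)
\]
when $T$ is large in terms of $k$, with $C'$ independent of $k$. The recursion gives $m_k\le C''kA_1^{-k(2-\e/4)}$, with $C''$ independent of $k$. For $k$ large, this is at most $\eta'A^{-2+\e/2}$.
\end{proof}

\begin{cor}\label{cor:count}
Assume that all balls with radius in $[\rho,T]$ are tame. Then, for all $x$ and all $\rho\le\rho'\le r\le T$,
\begin{gather}
\fint_{B_r(x)}e(y,\rho')\,dy\le C(\rho'/r)^{2-\e},\label{eq:count}\\
\fint_{B_r(x)}1_{X\setminus\cG}\le C\big((\rho/r)^{1/2}+E^{-1}\big).\label{eq:badfrac}
\end{gather}
\end{cor}
\begin{proof}
By Proposition~\ref{prop:decay} and Fubini's theorem, the integral of $e(\cdot,s/A)$ over a set is at most $C(n)A^{-2+\e/2}$ times the integral of $e(\cdot,s)$ over its $s$-neighborhood. Take $A$ so large that $C(n)\le A^{\e/2}$, and iterate over the scales $s=A^i\rho'\le r$. This gives~\eqref{eq:count}.

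For every $y$, the set $X\setminus\cG$ fills a fraction at most $C(\sqrt{e(y,\rho)}+E^{-1})$ of $B_\rho(y)$. Indeed, this follows from Proposition~\ref{prop:standard} if $e(y,\rho)\le\eta_0$, and is trivial otherwise. Averaging over $y$ gives~\eqref{eq:badfrac}.
\end{proof}

\section{Entropy estimates}\label{sec:entropy}
In this section we assume that all balls with radius in $[\rho,T]$ are tame, where $\rho\ge E^{K+2}$. We fix $x\in X$, and use the notation of~\S\ref{sec:heat}. Let $A_0$ be a large constant, and assume that $\tau_1:=A_0^2\rho^2\le T^2$. The constants $C$ do not depend on $A_0$.

\subsection{Monotonicity in dimension $n$}
Set
\[
Q(\tau):=\int\Big|\nabla^2f-\frac InP\Big|^2H.
\]
\begin{prop}\label{prop:entropy}
There is $\theta_0>0$, depending only on $n$ and $\Lambda$, such that for $A_0$ and then $T$ large,
\[
\vol B_{A_0\rho}(x)\ge\theta_0(A_0\rho)^n\qquad\text{and}\qquad\int_{\tau_1}^{T^2}\sqrt Q\,d\tau\le C\sqrt{\log T}.
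\]
\end{prop}
\begin{proof}
Let $\rho^2\le\tau\le T^2$, and let $\cG'\subset\cG$ be the union of the fibers within distance $\tau^{3/4}$ of $x$. By~\eqref{eq:badfrac} and the Gaussian bounds, $\int_{X\setminus\cG'}H\le C\zeta^2$, where
\[
\zeta(\tau):=(\rho^2/\tau)^{1/8}+E^{-1/2}.
\]
On $\cG'$ we have $|\nabla f|\le C\tau^{-1/4}$, so the relative oscillation of $H$ along a fiber is at most $CD\tau^{-1/4}\le E^{-1}$. We apply Lemma~\ref{lem:vertical}(ii) on $\cG'$, and the Cauchy--Schwarz inequality on its complement:
\[
\Big|I-\int\tr(P\nabla^2f)\,H\Big|\le C\zeta\sqrt M.
\]
Expand the square in $Q$, using $|P|^2\le n$ and $I^2\le2nM$. This gives the basic inequality
\begin{equation}\label{eq:key}
Q+\frac{I^2}n\le(1+C\zeta)M.
\end{equation}

Since $I'=-2M$, it follows that $(1/I)'\ge\frac2n(1-C\zeta)$. Integrating from $\rho^2$, we get
\begin{equation}\label{eq:I}
I\le\frac n{2\tau}(1+C\zeta)\qquad\text{for }\tau\ge\tau_1.
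\end{equation}
Now $\int_{\tau_1}^{T^2}\zeta\,d\tau/\tau\le C(A_0^{-1/4}+E^{-1/2}\log T)$, which is as small as we like. Therefore
\[
S(T^2)-S(\tau_1)\le\tfrac n2\log(T^2/\tau_1)+1.
\]
By (H1) and (H3), $\vol B_T(x)\ge c(n,\Lambda)T^n$. The first claim now follows from~\eqref{eq:heat}.

In the other direction, \eqref{eq:heat} and~\eqref{eq:tame} give $S(T^2)-S(\tau_1)\ge\frac n2\log(T^2/\tau_1)-C$. Together with~\eqref{eq:I}, this shows that
\[
\int_{\tau_1}^{T^2}\Big|\frac n{2\tau}-I\Big|\,d\tau\le C.
\]
Integrating by parts, and using $\tau I\le n$, we obtain
\[
\int_{\tau_1}^{T^2}\tau\Big(M-\frac{I^2}n\Big)\,d\tau=-\frac12\big[\tau I\big]_{\tau_1}^{T^2}+\int_{\tau_1}^{T^2}\frac{\tau I}n\Big(\frac n{2\tau}-I\Big)\,d\tau\le C.
\]
The integral of $\tau M$ over each dyadic interval is bounded, so also $\int\tau\zeta M\,d\tau\le C$. By~\eqref{eq:key}, $\int_{\tau_1}^{T^2}\tau Q\,d\tau\le C$. The second claim follows from the Cauchy--Schwarz inequality.
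\end{proof}

\subsection{The shape of the tori}
We first record that (H3) gives a $\delta_1$-standard ball $B_*$, of radius comparable to $T$, with $N_{B_*}\le C(n,\Lambda)$. Indeed, if $\delta_*$ is small, then by~(L1) a suitable ball in $F\times\BB_{T/\Lambda}$ carries a chart $u$ that is uniformly close to the projection. The projection is harmonic for the standard metric, so Caccioppoli's inequality shows that the gradients are close in the mean. Hence $[u]=\pm\gamma$, and $\Pi$ is small. By Proposition~\ref{prop:limit}(i) at the scale $T$, the function $N$ is bounded in measure on $X$. As $N\le C\log T$, we get
\begin{equation}\label{eq:top}
\fint_XN=o(\log T).
\end{equation}

\begin{prop}\label{prop:shape}
For $A_0$ and then $T$ large, every $\delta_1$-standard ball $B\subset B_{A_0\rho}(x)$ of radius $c_0A_0\rho$ satisfies $N_B\le\frac12\log E$.
\end{prop}
\begin{proof}
Set $\Sigma:=\{e(\cdot,\rho)>\eta_0\}$ and $\chi:=\min\{1,d(\cdot,\Sigma)/\rho\}$. By Lemma~\ref{lem:defect} and~\eqref{eq:count}, the set $\{\chi<1\}$ fills a fraction at most $C(\rho/r)^{2-\e}$ of any ball of radius $r\in[4\rho,T]$. Consider
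\[
\Phi(\tau):=\int\chi N\,H,\qquad\text{so that}\qquad\Phi'=\int\big(N\,\nabla f\cdot\chi+\chi\,\nabla f\cdot N\big)H.
\]
By~\eqref{eq:heat} and the Gaussian bounds, the first term contributes at most
\begin{equation}\label{eq:cut}
C\log T\cdot\frac1{\rho\sqrt\tau}\Big(\frac\rho{\sqrt\tau}\Big)^{2-\e}.
\end{equation}

For the second term, cover $\{\chi>0\}$ by balls $B_i=B_\rho(y_i)$ with $y_i\notin\Sigma$, whose doubles have bounded overlap. Each $B_i$ is standard. Let $u$ be a nearly minimizing chart on it, and put
\[
W:=\nabla f-\frac In\sum_au_a\nabla u_a.
\]
On $2B_i$ we have $|u|\le C\rho$. Therefore
\begin{gather*}
|\nabla f\cdot N|\le|W\cdot N|+CI\rho\sum_a|\nabla u_a\cdot N|,\\
|\nabla W|\le\Big|\nabla^2f-\frac InP\Big|+CI\Big(\Big|\sum_adu_a\otimes du_a-P\Big|+\rho|\nabla^2u|\Big).
\end{gather*}

The region $d(x,\cdot)>\tau$ contributes at most $Ce^{-c\tau}$ to $\Phi'$. Elsewhere $|\nabla f|\le C$, so $H$ varies by a bounded factor on balls of radius $3$. There we apply Lemma~\ref{lem:Killing} to $W$ and to the $\nabla u_a$, on unit balls, and then use Proposition~\ref{prop:standard}(ii). The contribution of $B_i$ is at most
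\[
C\int_{2B_i}\Big|\nabla^2f-\frac InP\Big|H+\frac C\tau\big(\sqrt{e(y_i,\rho)}+E^{-1}\big)\vol(B_i)\sup_{2B_i}H.
\]
We sum over $i$, using Lemma~\ref{lem:defect}, \eqref{eq:count} and the Gaussian upper bound. The total is at most
\begin{equation}\label{eq:main}
C\sqrt Q+\frac C\tau\Big(\Big(\frac\rho{\sqrt\tau}\Big)^{1/2}+E^{-1}\Big).
\end{equation}

Now integrate~\eqref{eq:cut} and~\eqref{eq:main} from $\tau_1$ to $T^2$. By Proposition~\ref{prop:entropy},
\[
\Phi(\tau_1)\le\Phi(T^2)+CA_0^{-1/2}\log T+C\sqrt{\log T},
\]
and $\Phi(T^2)=o(\log T)$ by~\eqref{eq:top}. For $A_0$ large, we have $\chi=1$ and $N\ge N_B$ on at least a quarter of $B$. At time $\tau_1$, this set has $H$-measure at least $1/C$. Thus
\[
N_B\le\big(CA_0^{-1/2}+o(1)\big)\log T,
\]
which is at most $\frac\e2\log T$ for $A_0$ and $T$ large.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}
\subsection{Proof of Theorem~B}
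Decrease $\theta_0$, if necessary, so that also $\vol B_T(x)\ge\theta_0T^n$ for all $x$. By~(L1) and compactness of the class of noncollapsed spaces, there is $c_0=c_0(n,\theta_0)>0$ with the following property. In a noncollapsed $\RCD(0,n)$ space, any ball of radius $s$ and volume at least $\theta_0s^n$ contains, well inside it, a ball of radius $c_0s$ that is so close to Euclidean that approximating balls have defect at most $\eta_0$. Fix this $c_0$. Then fix $A_0$ as in~\S\ref{sec:entropy}.

\smallskip
\emph{Step 1: for $T$ large, all balls with radius in $[E^{K+2},T]$ are tame.} First apply Proposition~\ref{prop:limit} at the scale $T$, starting from $B_*$. By Bishop--Gromov in the limit, the choice of $c_0$, and part~(iv), all balls with radius in $[T/A_0,T]$ are tame.

Suppose that all balls with radius in $[\rho,T]$ are tame, where $E^{K+2}\le\rho\le T/A_0$. We claim that all balls $B_r(x)$ with $\rho/2\le r\le\rho$ are tame, provided $T$ exceeds a bound independent of $\rho$. If not, take a sequence of counterexamples. The balls $B_{A_0\rho}(x)$ form an admissible sequence. By Proposition~\ref{prop:shape}, their standard subballs have median at most $\frac12\log E$.

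By Propositions~\ref{prop:limit}(ii) and~\ref{prop:entropy}, and Bishop--Gromov, the limit of $B_r(x)$ has volume ratio at least $\theta_0$. So $B_r(x)$ eventually contains a ball $B$ of radius $c_0r$ and defect at most $\eta_0$. By Proposition~\ref{prop:limit}(iv), $B$ is $\delta_1$-standard, and
\[
N_B\le\tfrac12\log E+O(1)\le\log E.
\]
Thus $B_r(x)$ is tame, a contradiction. Step~1 follows by induction.

\smallskip
\emph{Step 2: balls of very small defect.} Let $U\subset\cG$ be the union of the fibers of class $\pm\gamma$. It is open. Since $\int_\gamma\Om=1$, its fibers, suitably oriented, are special Lagrangian of phase zero. Put $\rho:=E^{K+2}$. We claim that
\begin{equation}\label{eq:incl}
X\setminus U\subset\Sigma_*:=\{y\mid e(y,\rho)>\rho^{-10n}\}.
\end{equation}

Let $y\notin\Sigma_*$. Then $B=B_\rho(y)$ is standard, with a chart $u$ of energy at most $C\rho^{-10n}$. Any unit ball in $B_{50\rho}(y)$ fills a fraction at least $c\rho^{-2n}$ of it. By Proposition~\ref{prop:standard}(i), each such ball contains a point where $N\le N_B+1$. Since $N$ is Lipschitz, $N\le2\log E$ on $B_{20\rho}(y)$. Hypotheses~(a) and~(b) of Proposition~\ref{prop:reg} hold at every point of this ball, by the same volume bound and the Poincar\'e inequality.

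So $u$ is a submersion there. The quantities $G$, $\Pi$ and $\Theta$ are uniformly close to their means, because their gradients are at most $CE^{-K_1}$ and their means over unit balls are close to those over $B$. Hence all fibers over $\BB_{10\rho}$ have volume at most $2$. The set $u^{-1}(\BB_{10\rho})$ is a trivial bundle over the ball. Any two points of $u^{-1}(0)$ are joined by a path inside it, since $u$ is a Gromov--Hausdorff approximation. Therefore $u^{-1}(0)$ is connected. By Proposition~\ref{prop:reg}, it is the central torus of a flat box, and its class is $\pm\gamma$. This proves~\eqref{eq:incl}.

\smallskip
\emph{Step 3: conclusion.} If $y\in\Sigma_*$, then $e(\cdot,4\rho)\ge c\rho^{-10n}$ on $B_\rho(y)$, by Lemma~\ref{lem:defect}. By~\eqref{eq:tame} and~\eqref{eq:count}, for $4\rho\le r\le T$, a maximal $\rho$-separated subset of $\Sigma_*\cap B_r(x)$ has at most
\[
C\rho^{10n}(r/\rho)^{n-2+\e}\le T^{C(n)\e}r^{n-2}
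\]
points. Each of the corresponding balls of radius $\rho$ has volume at most $C\rho^n$. This proves~(ii), with $C(n)\e$ in place of $\e$. Part~(i) is~\eqref{eq:tame}, and~(iii) follows from the definition of a flat box. As $\e$ is arbitrary, Theorem~B is proved.\qed

\subsection{Proofs of Theorem~A and Corollary~C}
We need the following consequence of~\cite[Theorem~1.3]{BL}, \cite{Li26} and~\cite{LiNA}, explained in~\cite[\S2.7]{Li26}. For the family~\eqref{eq:family}, it is proved in~\cite[\S9]{HJMM}. There is a nonempty open subset $V$ of an $n$-dimensional face of the essential skeleton, with a smooth strictly convex function on it, such that over compact subsets of $V$ the Calabi--Yau structure of $(X_t,T^2g_t)$ is uniformly asymptotic, in logarithmic coordinates, to the associated semi-flat structure. The fibers of the logarithm map over $V$ represent $\gamma$.

In particular, for the metric $T^2g_t$, the period $|\int_\gamma\Om|$ has a positive limit. We rescale by a further bounded factor, and rotate $\Om$, so that $\int_\gamma\Om=1$. Then (H1) holds by~\cite{LT}. Condition (H2) holds because $[\om]$ is a multiple of $c_1(L)$ comparable to $T$. Condition (H3) holds over a small ball in $V$. The constant $\Lambda$ is independent of $t$.

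By Bishop--Gromov, $X_t$ is covered by a bounded number of balls of radius $T$. So Theorem~A follows from Theorem~B, applied with a smaller $\e$, after scaling back. By (i) and (ii) of Theorem~B, a ball whose radius is a large multiple of $T^\e$ has more volume than its intersection with $X\setminus U$. It therefore meets $U$. Together with~(i), this gives Corollary~C.\qed

\subsection{Optimality}\label{sec:sharp}
Let $X_t=Y_t\times C_t^{n-2}$, where $Y_t$ is a polarized maximal degeneration of K3 surfaces and $C_t=\mathbb{C}^*/t^\Z$. Write $\theta+iy$ for a flat coordinate on one of the elliptic factors, with $\theta$ along the vanishing circle. Let $\Om'$ be the volume form of the remaining factors.

On a special Lagrangian $L$, we have $dy\wedge\im\Om'=\pm|dy|^2\,d\!\vol_L$. If $[L]=\gamma$, the integral of the left-hand side vanishes, so $y$ is constant on $L$. Thus every special Lagrangian torus in the class $\gamma$ is the product of circles with a special Lagrangian torus in $Y_t$.

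After hyperk\"ahler rotation, the latter is a smooth fiber of an elliptic fibration of $Y_t$. This fibration has a singular fiber, since $\chi(Y_t)\ne0$. Pick a point $p$ on it. Then any set $U_t$ as in Theorem~A is disjoint from $\{p\}\times C_t^{n-2}$. As $C_t$ has diameter comparable to one, at least $cT^{(n-2)(1-\e)}$ balls of radius $T^{-1+\e}$ are needed to cover $X_t\setminus U_t$.

\end{document}
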